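\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{question*}{Question}
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathsf P}
\newcommand{\Ht}{{\mathbf H}^2}
\newcommand{\h}{\mathfrak h}
\newcommand{\vx}{\mathsf x}
\newcommand{\vy}{\mathsf y}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\GL}{\mathsf{GL}}

\begin{document}

\title[Anosov hypergeometric groups]{Anosov hypergeometric groups of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The real hypergeometric equations of a given degree fall into chambers, according to how their local exponents interlace. We determine all chambers on which the monodromy is discrete and faithful. They are the chambers whose interlacing function has minimum at least two, and maximum at most three times its minimum, in absolute value. On these chambers, and on no others, the monodromy of every generic equation is relatively Anosov. This extends Filip's continuous families in $\Sp(4,\R)$ to all degrees. The proof attaches a sum of light cones to each edge of an ideal tessellation of the hyperbolic plane. As an application we obtain explicit thin monodromy groups in every degree $n\ge4$.
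\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A {\em hypergeometric group\/} is the group $\Gamma$ generated by the companion matrices $A,B$ of two coprime monic polynomials $f,g$ of degree $n\ge2$. It is the monodromy group of the differential equation for ${}_nF_{n-1}$ on the three-punctured sphere. We assume throughout that $f$ and $g$ are real, with all roots on the unit circle.

The monodromy $T=A^{-1}B$ at the third puncture is either a transvection or a reflection. Accordingly, let
\[
\Delta=\langle a\rangle*\langle t\rangle
\]
be the Fuchsian triangle group of type $(\infty,\infty,\infty)$ or $(2,\infty,\infty)$. Here $a$ and $b=at$ are parabolic, and $t$ is parabolic or of order two. The {\em monodromy representation\/} $\rho\colon\Delta\to\GL(n,\R)$ sends $a,b,t$ to $A,B,T$.

List the roots of $fg$ in the upper half-plane, with multiplicity, by their arguments
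\[
0<\theta_1\le\dots\le\theta_r<\pi .
\]
Let $\nu_0$ be the order of vanishing of $f/g$ at $1$. Put $\nu_k=\nu_{k-1}+2$ if the $k$-th root belongs to $f$, and $\nu_k=\nu_{k-1}-2$ if it belongs to $g$. Then $\nu_r$ is the order of vanishing of $g/f$ at $-1$. Call $(\nu_0,\dots,\nu_r)$ the {\em pattern\/} of $(f,g)$. The pairs with a given pattern form a {\em chamber}. A pair is {\em generic\/} if the $\theta_k$ are distinct.

The pattern determines the Hodge numbers of the equation (Fedorov \cite{Fe}). By Beukers--Heckman \cite{BH}, the group $\Gamma$ is bounded exactly when the roots interlace, that is, when all $|\nu_k|=1$. We are concerned with the opposite extreme.

\begin{question*}
Which patterns force $\rho$ to be discrete and faithful? Which force it to be Anosov?
\end{question*}

We call $\rho$ {\em relatively Anosov\/} if there are continuous equivariant maps $\xi$ and $\xi^*$ from $\partial\Ht$ to the lines and to the hyperplanes of $\R^n$ such that:
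\begin{itemize}
\item $\xi(p)\not\subset\xi^*(q)$ whenever $p\ne q$;
\item if $\gamma_k\to p$ and $\gamma_k^{-1}\to q$, then $\rho(\gamma_k)[v]\to\xi(p)$ for all $v\notin\xi^*(q)$.
\end{itemize}
This is the projective Anosov property of Canary--Zhang--Zimmer \cite{CZZ}. It implies that $\rho$ is discrete with finite kernel, and hence faithful.

In degree four, Brav--Thomas \cite{BT} showed by ping-pong that seven hypergeometric groups are free products. Filip--Fougeron \cite{FF} extended their cones to an infinite family. Filip \cite{Fi} then used Hodge theory to prove the Anosov property for a larger class, which includes the chambers
\[
(4),\quad(4,2),\quad(2,4),\quad(2,4,2).
\]
He suggested that his results should have analogues for hypergeometric equations of higher rank. Zhang \cite{Z} extended the method within $\mathsf{SO}(2,3)$. In degrees five and six, many individual integral groups have been treated by computer-assisted ping-pong \cite{BN,BDN,RTTW}. The families of Fuchs--Meiri--Sarnak \cite{FMS} have unbounded degree but real rank one.

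We answer the question in all degrees.

\begin{thmA*}
For a chamber with pattern $(\nu_0,\dots,\nu_r)$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\min_k|\nu_k|\ge2$ and $\max_k|\nu_k|\le3\min_k|\nu_k|$;
\item[(b)] $\rho$ is discrete and faithful for every pair in the chamber;
\item[(c)] $\rho$ is relatively Anosov for every generic pair in the chamber.
\end{enumerate}
\end{thmA*}

Genericity cannot be omitted from (c). The pair $f=(x-1)^6$, $g=(x+1)^2(x^2+1)^2$ satisfies (a), but the normalized powers of $B$ accumulate on matrices of rank three. A chamber violating (a) may still contain special discrete groups, such as that of the mirror quintic. We do not classify those.

Sarnak \cite[\S3.5]{Sa} asked for a certificate of thinness which applies to families of growing degree. Condition (a) is one.

\begin{thmB*}
Suppose that $f,g\in\Z[x]$ have degree $n\ge4$ and satisfy {\rm(a)}.
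\begin{itemize}
\item If $n$ is even, then $\Gamma\cong\Z*\Z$ is Zariski dense in a symplectic group.
\item If $n$ is odd, then $\Gamma\cong\Z*\Z/2$ is Zariski dense in an orthogonal group.
\item In both cases $\Gamma$ has infinite index in the integer points of that group.
\end{itemize}
\end{thmB*}

For $f=(x-1)^n$, condition (a) says that $-1$ is a root of $g$ of multiplicity at least $\max(2,n/3)$. When $n=6$ this singles out the fourteen groups A-1, \dots, A-14 of \cite{BDN}. It also holds for the mirror equation of any Calabi--Yau intersection of quadrics, cubics and quartics in projective space, provided that at least two degrees are even and the cubics do not outnumber the quadrics.

Our method has a parallel in the work of Charette--Drumm--Goldman \cite{CDG} on flat Lorentz $3$-manifolds. They cut the three-holed sphere into two ideal triangles and give each edge a cone of translations, spanned by null vectors. Disjointness of their crooked planes then follows from the positivity of a few coefficients. One configuration serves for a whole deformation space, even in the presence of cusps.

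We use a similar pair of triangles, and give each edge a direct sum of light cones. Condition (a) allows us to slice the pattern into layers, each of which defines a group of isometries of a real hyperbolic space. Groups of that kind were studied in \cite{FMS}. We reassemble the layers by a triangular matrix. This is the series connection of linear systems theory, and a matrix form of the description of hypergeometric systems as convolutions in Katz \cite{K}. Nesting of the cones then follows from positivity of coefficients, throughout the chamber.

\section{Hypergeometric groups}\label{sec:hyp}

We use Levelt's theorem \cite[Proposition 3.3, Theorem 3.5]{BH}. Suppose that two matrices have coprime characteristic polynomials $f,g$ and differ by a matrix of rank one. Then they act irreducibly on $\mathbb C^n$ and are simultaneously conjugate to $A,B$. In particular each of their eigenvalues has a single Jordan block.

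For a vector $\delta$ and a covector $\ell$, write $\delta\ell$ for the map $v\mapsto\ell(v)\delta$. Write
\[
T=1-\delta\ell,\qquad h_m=\ell(A^m\delta)\quad(m\in\Z).
\]
By irreducibility the $A^m\delta$ span $\R^n$, and the $\ell A^m$ span its dual. Since $B=A-A\delta\ell$,
\begin{equation}\label{eq:H}
H(x):=\frac{\det(1-xB)}{\det(1-xA)}=1+x\,\ell\big((1-xA)^{-1}A\delta\big)=1+\sum_{m\ge1}h_mx^m .
\end{equation}
At infinity the same function has the expansion $1-\sum_{m\ge0}h_{-m}x^{-m}$. Moreover $H(1/x)=\epsilon H(x)$, where $\epsilon=(-1)^{\nu_0}$. Therefore
\begin{equation}\label{eq:sym}
h_0=1-\epsilon,\qquad h_{-m}=-\epsilon h_m\quad(m\ge1).
\end{equation}
Thus $T$ is a transvection if the $\nu_k$ are even, and a reflection if they are odd.

Since $f(A^{-1})=0$, the formula $\Omega(A^i\delta,A^j\delta)=h_{j-i}$ defines a bilinear form, and $\Omega(\delta,\cdot)=\ell$. By \eqref{eq:sym} it is $\Gamma$-invariant, alternating if $\epsilon=1$, and symmetric if $\epsilon=-1$. It is nondegenerate by irreducibility.

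\begin{lemma}\label{lem:lorentz}
Suppose that every $\nu_k$ equals $1$ or $3$; here we allow $n=1$. Then $\Omega$ has signature $(1,n-1)$ and $\Omega(\delta,\delta)=2$. Both $A$ and $-T$ preserve the light cone
\[
\{v\mid\Omega(v,v)\ge0,\ \ell(v)\ge0\}.
\]
\end{lemma}

The proof is given in the Appendix. We use the following standard facts about a light cone. It is self-dual. On it, $\Omega(v,v)^{1/2}$ is superadditive and $\Omega(v,w)^2\ge\Omega(v,v)\Omega(w,w)$. Two nonzero vectors in it are orthogonal only if they are null and proportional.

\section{Ideal polygons and the three-holed sphere}\label{sec:THS}

Let $p_a,p_b,p_t$ be the fixed points of $a,b,t$. The triangles $p_bp_ap_t$ and $p_a(tp_b)p_t$ together form a fundamental domain for $\Delta$. Let $e$ be the geodesic joining $p_a$ to $p_b$. Its stabilizer in $\Delta$ is trivial.

The translates of $e$, called {\em edges}, cut $\Ht$ into the translates of an ideal polygon $\Pi$. This polygon has stabilizer $\langle t\rangle$ and sides $t^je$, $t^ja^{-1}e$. It is a quadrilateral if $t^2=1$. Otherwise its sides accumulate at $p_t$. Fix a basepoint $o$ inside $\Pi$. We write $\gamma_k\to p$ when $\gamma_ko\to p$.

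The edge $e$ bounds a half-plane $\h_+$ containing $a\Pi$ and a half-plane $\h_-$ containing $\Pi$. From now on a {\em half-plane\/} means a translate of $\h_\pm$. A half-plane $\h$ contains one polygon adjacent to its boundary. The remaining sides of that polygon cut off the {\em children\/} of $\h$:
\begin{itemize}
\item the children of $\h_+$ are the $at^j\h_+$, and the $at^ja^{-1}\h_-$ with $t^j\ne1$;
\item the children of $\h_-$ are the $t^ja^{-1}\h_-$, and the $t^j\h_+$ with $t^j\ne1$.
\end{itemize}
Exactly two children share an endpoint with their parent. For $\h_\pm$ they are $a^{\pm1}\h_\pm$ and $b^{\pm1}\h_\pm$. Two nested half-planes are joined by a unique finite chain of children.

\section{Sums of light cones}\label{sec:sum}

In \S\S\ref{sec:sum}--\ref{sec:limit} we assume (a). Consecutive $\nu_k$ differ by $2$, so they all have one sign. Exchanging $f$ and $g$ changes $\rho$ by an automorphism of $\Delta$ which preserves the cusps. We may therefore assume that
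\[
2\le c\le\nu_k\le3c,\qquad c=\min_k\nu_k .
\]

For $1\le i\le c$, put $\nu_k^{(i)}=3$ if $\nu_k\ge c+2i$, and $\nu_k^{(i)}=1$ otherwise. Then $\nu_k=\sum_i\nu_k^{(i)}$, and each step from $k-1$ to $k$ changes exactly one of these {\em layers}. Assign the $k$-th root and its conjugate to that layer. Also give layer $i$ the roots $1$ and $-1$, with multiplicities $\nu_0^{(i)}$ and $\nu_r^{(i)}$. This yields factorizations
\[
f=f_1\cdots f_c,\qquad g=g_1\cdots g_c,
\]
in which each pair $(f_i,g_i)$ satisfies Lemma~\ref{lem:lorentz}.

Let $V_i,A_i,B_i,\delta_i,\ell_i,\Omega_i$ be the data of $(f_i,g_i)$, and let $K_i$ be its light cone. Put $R_i=\delta_i\ell_i-1$. Then $A_i$ and $R_i$ are isometries preserving $K_i$. Also $A_iR_i=-B_i$ and $\ell_i(\delta_i)=2$. Define
\[
V=\bigoplus V_i,\qquad K=\bigoplus K_i,\qquad\sigma=\sum\delta_i,\qquad\ell=\sum\ell_i .
\]
The vector $\sigma$ is interior to $K$, and $\ell>0$ on $K\setminus0$. Let $D$ and $E$ be block diagonal, with blocks $A_i$ and $(-1)^{i-1}$ respectively. Set
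\[
P=1+\sum_{i>j}\delta_i\ell_j,\qquad Q=\sigma\ell-P=\bigoplus_iR_i+\sum_{i<j}\delta_i\ell_j .
\]
Because $\ell_i(\delta_i)=2$, each of the following identities reduces to an alternating sum:
\begin{equation}\label{eq:id}
PEP=E,\qquad PE\sigma=\sigma,\qquad\ell EP=(-1)^{c-1}\ell .
\end{equation}

The matrices $DP$ and $-DQ$ are block triangular, with characteristic polynomials $f$ and $g$. Their difference is $D\sigma\ell$. By Levelt's theorem we may take
\[
A=DP,\qquad B=-DQ,\qquad T=1-\delta\ell,\qquad\delta=P^{-1}\sigma=E\sigma .
\]

\section{Nesting of cones}\label{sec:nest}

Give each half-plane a {\em frame\/} in $\GL(V)$:
\[
F(\gamma\h_+)=\rho(\gamma),\qquad F(\gamma\h_-)=\rho(\gamma)E .
\]
The cone attached to $\h$ is $\pm F(\h)K$. To compare it with the cones of the children, define three kinds of {\em letters\/}:
\begin{itemize}
\item the {\em $U$-letters\/} $U_+=DP=A$ and $U_-=PD^{-1}=EA^{-1}E$;
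\item the {\em $L$-letters\/} $L_+=DQ=-B$ and $L_-=QD^{-1}=-EB^{-1}E$;
\item the {\em straight letters\/} $D^iMD^{-i'}$, where $i,i'\in\{0,1\}$ and $M$ is one of $j\sigma\ell+P$, $j\sigma\ell+Q$, $j\sigma\ell\pm E$ for an integer $j\ge1$.
\end{itemize}
The first two kinds are {\em turning\/} letters. A {\em word\/} is a product of letters in which $U_+$ is never adjacent to $U_-$, and $L_+$ is never adjacent to $L_-$. Words act from right to left.

\begin{lemma}\label{lem:letters}
If $\h'\subsetneq\h$, then $F(\h)^{-1}F(\h')$ is, up to sign, a nonempty word. If $\h$ and $\h'$ have no common endpoint, this word contains a straight letter or turning letters of both kinds.
\end{lemma}

\begin{proof}
We have $T^j=1-j\delta\ell$, where $j\in\Z$ if $c$ is even and $j\in\{0,1\}$ if $c$ is odd. Put $j'=(-1)^{c-1}j$. By \eqref{eq:id}, $A^{-1}E=EPD^{-1}$, and we obtain:
\[
\begin{array}{c|c|c}
\h&\text{child }\h'&F(\h)^{-1}F(\h')\\\hline
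\h_+&at^j\h_+&D(P-j\sigma\ell)\\
\h_+&at^ja^{-1}\h_-&D(E-j'\sigma\ell)D^{-1}\\
\h_-&t^j\h_+&E-j\sigma\ell\\
\h_-&t^ja^{-1}\h_-&(P-j'\sigma\ell)D^{-1}
\end{array}
\]
In the two middle rows $j\ne0$. Since $P-j\sigma\ell=-\big((j-1)\sigma\ell+Q\big)$, every entry is a letter up to sign.

The letters $U_\pm$ and $L_\pm$ come from the children $a^{\pm1}\h_\pm$ and $b^{\pm1}\h_\pm$. They preserve the type $\pm$ of the half-plane, so a chain of children produces a word. A chain producing a power of one turning letter keeps a common endpoint.
\end{proof}

Apart from the outer powers of $D$, every letter has the form
\begin{equation}\label{eq:form}
\bigoplus_iJ_i+\sum_{i,j}m_{ij}\delta_i\ell_j,\qquad J_i\in\{1,R_i\},\quad m_{ij}\in\Z_{\ge0}.
\end{equation}
Hence every letter preserves $K\setminus0$ and the interior of $K$, and its $i$-th diagonal block does the same for $K_i$. In particular the cones of nested half-planes are nested.

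Call a letter {\em descending\/} if $m_{ij}\ge1$ for all $i>j$, and {\em ascending\/} if $m_{ij}\ge1$ for all $i<j$. The $U$-letters are descending, the $L$-letters are ascending, and the straight letters are both. A block with $m_{ij}\ge1$ maps $K_j\setminus0$ into the interior of $K_i$.

\begin{thm}\label{thm:discrete}
The representation $\rho$ is discrete and faithful.
\end{thm}

\begin{proof}
For $v\in K$ put $|v|_i=\Omega_i(v_i,v_i)^{1/2}$. By \eqref{eq:form} and superadditivity, no letter decreases $|v|_i$.

Apply to $\delta_1$ a word $w$ containing a descending letter. At every stage the first block has $\ell_1\ge2$. So the descending letter adds at least $2\delta_c$ to the last block, and $|w\delta_1|_c\ge2\sqrt2$. Likewise $|w\delta_c|_1\ge2\sqrt2$ if $w$ contains an ascending letter. As $c\ge2$, all nonempty words avoid a fixed neighborhood of the block diagonal matrices $\pm1,\pm E$.

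If $\gamma\ne1$, then $\gamma e\ne e$, so one of $\gamma\h_\pm$ lies properly in one of $\h_\pm$. By Lemma~\ref{lem:letters}, some $\pm E^i\rho(\gamma)E^{i'}$ is a nonempty word. Thus $\rho(\gamma)$ avoids a fixed neighborhood of the identity.
\end{proof}

The {\em cycle\/} of the polygon $\gamma\Pi$ is the vector $\pm\rho(\gamma)\delta$. A {\em tail\/} is a vector $w\sigma$ or $wD\sigma$, and a {\em head\/} is a covector $\ell w$ or $\ell D^{-1}w$, where $w$ is a possibly empty word. We have
\[
\delta=E\sigma,\quad A\delta=D\sigma,\quad\ell T=\pm\ell,\quad\ell A^{-1}E=\pm\ell D^{-1}.
\]
Together with Lemma~\ref{lem:letters}, these give the following.

\begin{lemma}\label{lem:cycles}
Let $v$ be the cycle of a polygon, and let $\h$ be a half-plane. If the polygon lies in $\h$, then $\pm F(\h)^{-1}v$ is a tail. Otherwise $\pm\Omega(v,F(\h)\,\cdot\,)$ is a head.\qed
\end{lemma}

Heads are positive on $K\setminus0$, and any two distinct polygons are separated by an edge. Consequently
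\begin{equation}\label{eq:nonzero}
\ell(\rho(\gamma)\delta)\ne0\qquad\text{for all }\gamma\notin\langle t\rangle .
\end{equation}

\section{The limit curve}\label{sec:limit}

Assume now that $(f,g)$ is generic. Let $X$ and $X^*$ be the closures of the sets of tails and of heads in $\PP(V)$ and $\PP(V^*)$. We represent their points by vectors in $K$ and in its dual cone. Two remarks will be used repeatedly.

{\em Compactness.} The letters, scaled to norm one, have compact closure. The only new limit points are multiples of the maps $D^i\sigma\ell D^{-i'}$, which send $K\setminus0$ into the interior of $K$.

{\em Duality.} Take adjoints with respect to $\bigoplus\Omega_i$. The adjoint of a letter is a letter of the same kind for the factors taken in reverse order. Under this operation heads correspond to tails.

The isometries $A_i$ and $A_iR_i$ preserve $K_i$ and have eigenvalues of modulus one. By the Perron--Frobenius theorem they fix nonzero vectors $\vx_i\in K_i$ and $\vy_i\in K_i$ respectively. These are unique up to scale, since the eigenvalue $1$ has one Jordan block. Both $U$-letters fix $\vx_c$, and both $L$-letters fix $\vy_1$.

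\begin{lemma}\label{lem:cusp}
Let $Z\subset K$ be compact. If $v_1\ne0$ for all $v\in Z$, then $[U_\pm^mv]\to[\vx_c]$ uniformly on $Z$ as $m\to\infty$. If $v_c\ne0$ for all $v\in Z$, then $[L_\pm^mv]\to[\vy_1]$ uniformly on $Z$.
\end{lemma}

\begin{proof}
Let $W=U_\pm$, with diagonal blocks $W_i$. The case of $L_\pm$ is the same with the blocks in reverse order.

The last block of $Wv$ is $W_cv_c+s(v)\delta'$. Here $\delta'$ is $\delta_c$ or $A_c\delta_c$, and $s$ is a linear functional which vanishes on $V_c$ and is positive on $K\setminus V_c$. Hence
\begin{equation}\label{eq:duhamel}
(W^mv)_c=W_c^mv_c+\sum_{j=0}^{m-1}s(W^{m-1-j}v)\,W_c^j\delta' .
\end{equation}
Put $\eta_j=\ell_c(W_c^j\delta')\ge2$. Take $v_k\in Z$ and $m_k\to\infty$, and put $N_k=\ell(W^{m_k}v_k)$. Suppose that $W^{m_k}v_k/N_k\to u$. By \eqref{eq:duhamel},
\begin{equation}\label{eq:sum}
\sum_{j<m_k}\eta_j\,s(W^{m_k-1-j}v_k)\le N_k .
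\end{equation}

The number $s(W^iv)$ is at least a constant times $\|W_1^iv_1\|$. The eigenvalues of $W_1$ have modulus one, so $\sum_i\|W_1^iv_1\|$ diverges. The divergence is uniform on $Z$, by Dini's theorem. Thus $N_k\to\infty$.

By genericity, the eigenvalues of $W$ other than $1$ are simple. So the corresponding components of $W^{m_k}v_k$ are bounded, and $u$ lies in the generalized eigenspace for $1$. The numbers $s(W^{-1-j}u)$, $j\ge0$, are therefore polynomial in $j$. They are nonnegative, and summable by \eqref{eq:sum}. Hence they all vanish, and $u\in K_c$.

If $\vx_c$ is timelike, then $W_c$ is semisimple, so $[u]=[\vx_c]$. If $\vx_c$ is null, then $W_c$ is parabolic and $\eta_j\to\infty$. Each individual term of \eqref{eq:sum} is $o(N_k)$, so
\[
\sum_{j<m_k}s(W^{m_k-1-j}v_k)=o(N_k).
\]
Pairing \eqref{eq:duhamel} with $\vx_c$ now gives $\Omega_c(\vx_c,u)=0$. Again $[u]=[\vx_c]$.
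\end{proof}

An ascending letter sends every nonzero vector of $K$ to one with nonzero first block. So, by compactness, every tail is a multiple of some $U_\pm^mv$, with $m\ge0$ and $v$ in a fixed compact set on which $v_1\ne0$. The analogous statement holds for $L_\pm$. Lemma~\ref{lem:cusp} therefore has the following consequences.

\begin{enumerate}
\item[(X1)] A tail whose word begins on the left with $m$ copies of a $U$-letter tends projectively to $[\vx_c]$ as $m\to\infty$, uniformly. For an $L$-letter the limit is $[\vy_1]$.
\item[(X2)] The only point of $X$ with zero first block is $[\vx_c]$. The only one with zero last block is $[\vy_1]$.
\item[(X3)] By duality, the only point of $X^*$ vanishing on $V_1$ is $[\Omega_c(\vy_c,\cdot)]$. The only one vanishing on $V_c$ is $[\Omega_1(\vx_1,\cdot)]$.
\end{enumerate}

\begin{lemma}\label{lem:key}
Let the word $w$ contain a straight letter or turning letters of both kinds. Then $\varphi(wv)>0$ for all $\varphi\in X^*$ and $v\in X$.
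\end{lemma}

\begin{proof}
The word contains a descending letter and an ascending letter, possibly equal. So each off-diagonal block $w_{ij}$ maps $K_j\setminus0$ into the interior of $K_i$.

Suppose that $\varphi(wv)=0$. Then $\varphi$ and $v$ are supported on the same single block. By (X2) it is the first or the last. By duality we may assume that it is the last. Then (X2) and (X3) give $v=\vx_c$ and $\varphi=\Omega_c(\vy_c,\cdot)$.

If an ascending letter acted strictly before a descending one, then $w_{cc}$ would map $K_c\setminus0$ into the interior, by way of the first block. Hence $w$ is $L^{m'}U^m$ or $L^{m'}SU^m$, where $U$ is a $U$-letter, $L$ is an $L$-letter and $S$ is straight. Now $Uv=v$ and $\varphi L=\varphi$. So $\varphi(v)=0$ or $\varphi(Sv)=0$.

In the second case the last diagonal block of $S$ must be $A_c^iR_cA_c^{-i'}$ with $i,i'\in\{0,1\}$. Every other possibility maps $K_c\setminus0$ into the interior. Since $A_c\vx_c=\vx_c$ and $R_c\vy_c=A_c^{-1}\vy_c$, we get $\varphi(Sv)=\varphi(v)$.

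In both cases $\Omega_c(\vy_c,\vx_c)=0$. Thus $\vx_c$ is a null vector which is an eigenvector of both $A_c$ and $B_c$. Irreducibility forces $\dim V_c=1$. But then $V_c$ has no nonzero null vectors.
\end{proof}

For a half-plane $\h$, let $X(\h)\subset\PP(V)$ be the closure of the set of cycles of the polygons in $\h$.

\begin{lemma}\label{lem:shrink}
Let $\h_0\supset\h_1\supset\cdots$ be a chain of children, with letters $M_1,M_2,\dots$. Suppose that the sequence is not eventually equal to a single turning letter. Then the diameter of $X(\h_k)$ tends to zero.
\end{lemma}

\begin{proof}
Suppose first that every run of equal turning letters has length at most $R$. Then any $R+1$ consecutive letters include a descending one and an ascending one. So any $3(R+1)$ consecutive letters include a descending, an ascending and a descending letter, in that order.

Apply such a product to a vector in $K\setminus0$. The first of the three letters makes the last block nonzero. The second makes all other blocks interior. The third makes the last block interior. By compactness, these products map $\PP(K)$ into a fixed compact subset of its interior. They therefore contract the Hilbert metric by a uniform factor (Birkhoff \cite{Bi}). So the sets $\PP(M_1\cdots M_kK)$ shrink to a point, and so do the $X(\h_k)$.

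Suppose instead that there are arbitrarily long runs. Write
\[
M_1\cdots M_k=wMW^m,
\]
where $W$ is a turning letter, $M\ne W$, and $m$ is large. Let $u$ be the unit vector along $\vx_c$ or $\vy_1$, according to the kind of $W$. By (X1), $[u]\in X$. Also by (X1), every point of $X(\h_k)$ is $[F(\h_0)wMv]$ for a unit vector $v$ which is uniformly close to $u$.

Lemma~\ref{lem:key} applies to $MW$, and $Wu=u$. By compactness there is a constant $\kappa>0$, independent of $M$, with
\[
\varphi(Mu)\ge\kappa\|\varphi\|\,\|M\|\qquad(\varphi\in X^*).
\]
Hence $\varphi(Mv)/\varphi(Mu)\to1$ as $m\to\infty$, uniformly in $\varphi$, $M$ and $v$.

The straight letter $S=\sigma\ell-E=-ET$ is invertible. So the covectors $\psi_i=\ell U_+^iS$, $0\le i<n$, form a basis of $V^*$. Each $\psi_iw$ is a head. Therefore the coordinates of $wMv$ and $wMu$ in this basis have ratios tending to $1$. The diameters tend to zero along a subsequence, and they are nonincreasing.
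\end{proof}

\begin{thm}\label{thm:anosov}
The representation $\rho$ is relatively Anosov.
\end{thm}

\begin{proof}
{\em The map $\xi$.} We claim that if $\gamma_k\to p$, then $\rho(\gamma_k)[\delta]$ converges to a point $\xi(p)$ depending only on $p$.

Suppose that $p$ is not a cusp. A ray to $p$ crosses infinitely many edges, and so determines a chain of children. Its letters are not eventually equal to a single turning letter, since such a chain closes down on a cusp. Each member of the chain contains $\gamma_k\Pi$ for large $k$. Now apply Lemma~\ref{lem:shrink}.

Suppose that $p=p_a$. The orbit of $o$ avoids a horoball at $p_a$. Hence $\gamma_k\Pi$ lies in $a^{m_k}\h_+$ or in $a^{-m_k}\h_-$, with $m_k\to\infty$. By (X1) the limit is $[\vx_c]$, a point fixed by $E$. In the same way $\xi(p_b)=[\vy_1]$.

Suppose that $t$ is parabolic and $p=p_t$. Then $\gamma_k=t^{j_k}\gamma_k'$, where $|j_k|\to\infty$ and either $\gamma_k'=1$ or $\gamma_k'\Pi\subset\h_+\cup a^{-1}\h_-$. In the latter case $v=\rho(\gamma_k')\delta$ satisfies $|\ell(v)|\ge\kappa\|v\|$ for a fixed $\kappa>0$, by Lemma~\ref{lem:cycles}. Since $T^jv=v-j\ell(v)\delta$, the limit is $[\delta]$.

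The other cusps are translates of these, so the claim holds. The map $\xi$ is equivariant, and a diagonal argument shows that it is continuous. If $p$ lies in the closed arc at infinity of a half-plane $\h$, then $\xi(p)\in X(\h)$. Let $\xi^*(p)$ be the $\Omega$-orthogonal hyperplane of $\xi(p)$.

{\em Transversality.} Let $p\ne q$. If one of them is a cusp in the orbit of $p_t$, we may assume that $q=p_t$. Then $p$ lies in the closed arc of a half-plane $\h$ which does not contain $\Pi$. By Lemma~\ref{lem:cycles}, $\Omega(\delta,\cdot)$ is nonzero on $X(\h)$, as required.

Otherwise $p$ and $q$ lie in the closed arcs of arbitrarily small half-planes $\h$ and $\h'$. Choose these with disjoint closures, and let $\h''$ be the half-plane complementary to $\h'$. By Lemma~\ref{lem:letters}, $F(\h'')^{-1}F(\h)=\pm w$ for a word $w$ as in Lemma~\ref{lem:key}. By Lemma~\ref{lem:cycles},
\[
F(\h)^{-1}\xi(p)\in X,\qquad\Omega(\xi(q),F(\h'')\,\cdot\,)\in X^* .
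\]
Lemma~\ref{lem:key} now gives $\Omega(\xi(q),\xi(p))\ne0$.

{\em Dynamics.} Let $\gamma_k\to p$ and $\gamma_k^{-1}\to q$. Let $M$ be any limit of $\rho(\gamma_k)/\|\rho(\gamma_k)\|$. For each $\gamma\in\Delta$ we have $\gamma_k\gamma\to p$, so $M\rho(\gamma)\delta$ lies in the line $\xi(p)$. The vectors $\rho(\gamma)\delta$ span $V$, so $M$ has image $\xi(p)$.

The $\Omega$-adjoint of $M$ is a limit of multiples of $\rho(\gamma_k^{-1})$. By the same argument its image is $\xi(q)$. Therefore $M$ has kernel $\xi^*(q)$. It follows that $\rho(\gamma_k)[v]\to\xi(p)$ for every $v\notin\xi^*(q)$.
\end{proof}

\section{The discrete chambers}\label{sec:chambers}

We now drop assumption (a). The generic pairs of a chamber form the interior of the simplex
\[
0\le\theta_1\le\dots\le\theta_r\le\pi .
\]
The companion matrices and the coefficients $h_m$ in \eqref{eq:H} are continuous on the closed simplex, although $f$ and $g$ may acquire common roots on its boundary. Let $z_k$ be the vertex at which the first $k$ angles are $0$ and the others are $\pi$. At $z_k$,
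\begin{equation}\label{eq:vertex}
H(x)=\left(\frac{1+x}{1-x}\right)^{\nu_k}.
\end{equation}

\begin{lemma}\label{lem:small}
If some $|\nu_k|\le1$, then at every generic pair near $z_k$ the representation $\rho$ is either nondiscrete or unfaithful.
\end{lemma}

\begin{proof}
View $A$ and $B$ as multiplication by $x$, modulo $f$ and modulo $g$, on the polynomials of degree less than $n$. At $z_k$ the greatest common divisor $d$ of $f$ and $g$ has degree at least $n-1$. The multiples of $d$ form an invariant subspace of dimension at most one, and $A=B$ on the quotient. All eigenvalues are $\pm1$. So $A$ and $B$ are simultaneously triangular at $z_k$.

Choose two elements of $[\Delta,\Delta]$ which generate a free group of rank two. At $z_k$ their images are unipotent and triangular. Conjugation by a diagonal matrix brings both as close to the identity as we like.

By the Zassenhaus lemma \cite[Theorem 8.16]{Ra}, the identity of $\GL(n,\R)$ has an open neighborhood such that every discrete group generated by elements of it is nilpotent. Near $z_k$ the two conjugated images lie in this neighborhood. So they do not generate a discrete free group of rank two.
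\end{proof}

\begin{lemma}\label{lem:large}
If all $\nu_k$ are positive and some $\nu_j>3\nu_i$, then $\rho$ is unfaithful at some generic pair.
\end{lemma}

\begin{proof}
Replacing $(A,B)$ by $(-B,-A)$ reverses the pattern and does not affect faithfulness, since $\Delta$ has trivial center. So assume that $i<j$. Put $d=(\nu_j-\nu_i)/2$, so that $d>\nu_i$.

Send $\theta_1,\dots,\theta_i$ to $0$, send $\theta_{i+1},\dots,\theta_j$ to $\pi/2$, and send the remaining angles to $\pi$. At this point of the simplex,
\[
H(x)=\left(\frac{1+x}{1-x}\right)^{\nu_i}\left(\frac{(1+x)^2}{1+x^2}\right)^{d}.
\]
The two nonreal poles have higher order than the pole at $1$. Thus
\[
h_m=m^{d-1}\big(C\cos(m\pi/2+\phi)+o(1)\big)
\]
with $C\ne0$, and some $h_m$ with $m\ge1$ is negative.

By \eqref{eq:vertex}, the same $h_m$ is positive at $z_i$. The interior of the simplex is connected and dense, so $h_m$ vanishes at a generic pair. There $h_{-m}=0$ as well, by \eqref{eq:sym}. Hence $T$ commutes with $A^mTA^{-m}$. But $t$ and $a^mta^{-m}$ do not commute in $\Delta$.
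\end{proof}

\begin{proof}[Conclusion of proof of Theorem~A]
Theorems~\ref{thm:discrete} and~\ref{thm:anosov} show that (a) implies (b) and (c). Conversely, each of (b) and (c) implies that $\rho$ is discrete and faithful at every generic pair. By Lemma~\ref{lem:small}, all $|\nu_k|\ge2$. So the $\nu_k$ have one sign, which we may take to be positive. Lemma~\ref{lem:large} then gives (a).
\end{proof}

\section{Thin subgroups of arithmetic groups}

Suppose that $f,g\in\Z[x]$ satisfy (a) and that $n\ge4$. Since the $\nu_k$ have one sign, $n\equiv\nu_0\pmod2$. By Theorem~A, $\Gamma\cong\Delta$ is $\Z*\Z$ for even $n$, and $\Z*\Z/2$ for odd $n$. It lies in $\mathsf G(\Z)$, where $\mathsf G$ is the isometry group of the rational form $\Omega$.

We check that $\Gamma$ is primitive. Suppose that it permutes the summands of a nontrivial decomposition $\mathbb C^n=\bigoplus W_j$. By irreducibility it does so transitively.

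If $T$ preserves every summand, then $\delta$ lies in one of them and $\ell$ vanishes on the others. An element moving that summand contradicts \eqref{eq:nonzero}. If $T$ moves a summand, then the rank one map $T-1$ is injective on it. All summands are then lines, and $\Gamma$ is virtually abelian, which is false.

A primitive hypergeometric group which preserves $\Omega$ and is infinite modulo scalars is Zariski dense in $\mathsf G$ \cite[Theorem 6.5]{BH}. This applies to $\Gamma$.

Finally, $\Gamma$ has virtual cohomological dimension one. By Borel--Serre \cite{BS}, that of $\mathsf G(\Z)$ is the dimension of the symmetric space minus the rational rank. For $\Sp(2m)$ with $m\ge2$ this is $m^2\ge4$. For $\mathsf O(p,q)$ it is at least $pq-\min(p,q)$. Here $p+q\ge5$, and $pq\ne0$ because $\Gamma$ is infinite, so this number is at least $3$. Thus $\Gamma$ has infinite index in $\mathsf G(\Z)$, which proves Theorem~B.\qed

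\appendix
\section*{Appendix. Proof of Lemma~\ref{lem:lorentz}}

Assume first that $\nu_0=\nu_r=1$. Then $n=2k+1$. The nonreal roots of $f$ and $g$ in the upper half-plane have arguments $\alpha_j$ and $\beta_j$ satisfying
\[
0<\alpha_1<\beta_1<\dots<\alpha_k<\beta_k<\pi .
\]
Put $y=(1-x)/(1+x)$, $s_j=\tan^2(\alpha_j/2)$ and $u_j=\tan^2(\beta_j/2)$. For a constant $\kappa>0$,
\[
\frac{H}{y}=\frac{\kappa}{y^2}\prod_{j=1}^k\frac{y^2+u_j}{y^2+s_j}.
\]
As a function of $y^2$, this has a positive residue at $0$. It has a negative residue at each $-s_j$, because $s_1<u_1<\dots<s_k<u_k$. Returning to $x$, we find positive constants $c_0,\dots,c_k$ with
\[
H=c_0\,\frac{1+x}{1-x}-\sum_{j=1}^kc_j\,\frac{1-x^2}{1-2x\cos\alpha_j+x^2},\qquad c_0-\sum_{j=1}^kc_j=1 .
\]
By \eqref{eq:H} and \eqref{eq:sym},
\[
h_m=2c_0-2\sum_{j=1}^kc_j\cos m\alpha_j\qquad(m\in\Z).
\]
Hence $h_1\ge h_0=2$. Moreover the Gram matrix $(h_{j-i})_{0\le i,j<n}$ is a matrix of rank one minus a positive semidefinite matrix. So it has at most one positive eigenvalue.

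Both conclusions survive the limits $\alpha_1\to0$ and $\beta_k\to\pi$, which produce all the cases with $\nu_0=3$ or $\nu_r=3$. In every case $\Omega$ is nondegenerate and $\Omega(\delta,\delta)=2$. So its signature is $(1,n-1)$. The isometry $-T$ fixes $\delta$, and $\Omega(\delta,A\delta)=h_1>0$. Therefore $-T$ and $A$ preserve the light cone containing $\delta$.\qed

\end{document}
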